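# Polylogarithmic Sketches for Shift Distances

Claude

*Autonomous unpublished manuscript*

## Abstract

The shift distance between two strings of length $n$ is their smallest Hamming distance over all cyclic rotations. We show that each string can be compressed, independently of the other, to $O(\epsilon^{-2}\log^3 n)$ bits, so that the two sketches give a $(1\pm\epsilon)$-approximation of the Hamming distance at every rotation. Encoding and decoding take near-linear time for constant $\epsilon$. The best previous sketches had size $\tilde O(\epsilon^{-1.5}\sqrt n)$, and polylogarithmic size was known only with approximation $O(\log^2 n)$.

For a constant gap, we show that $\Theta(\log^2 n)$ bits are necessary and sufficient to list the good rotations. We also show that $\Omega(\log n)$ bits are needed to decide whether one exists. The upper bound extends to Euclidean distances under any finite group of symmetries, at a cost of the square root of the largest dimension of an irreducible representation.

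## 1 Introduction

Can two signals be compared from short summaries if, when the summaries are written, nobody knows how the signals should be aligned? We study the basic case, where the unknown alignment is a cyclic rotation.

For $x\in\Sigma^n$ and $s\in\mathbb Z_n$, let $(\sigma^s x)_i=x_{i+s}$. The *shift distance* is
$$\mathrm{sh}(x,y)=\min_{s\in\mathbb Z_n}\mathrm{Ham}(x,\sigma^s y).$$
A *sketch* of size $B$ is a random map $\mathrm{sk}$ from inputs to $\{0,1\}^B$. Its randomness is public and independent of the inputs. A decoder receives $\mathrm{sk}(x)$ and $\mathrm{sk}(y)$, and sees neither string.

Without rotations, $\tilde O(\epsilon^{-2})$ bits suffice for a $(1\pm\epsilon)$-approximation [AMS99]. With rotations, even a constant factor has remained open. Problem 48 of the sublinear.info list [Sub] asks how small a sketch can be if it must distinguish $\mathrm{sh}(x,y)\le n/c$ from $\mathrm{sh}(x,y)>n/10$ for a constant $c$. In particular, it asks whether constant size is possible. Earlier work follows three approaches.

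**Embeddings.** One can embed the shift distance into $\ell_1$ and sketch the image. This gives an $O(\log^2 n)$-approximation with $\tilde O(1)$ bits [AIK08]. It cannot give a constant factor, because the required distortion grows with $n$ [KN06].

**Birthday arguments.** If each encoder sketches about $\sqrt n$ rotations of its string, then every relative rotation is represented by some pair. Crouch and McGregor [CM11] obtained $(1\pm\epsilon)$-approximate sketches of size $\tilde O(\epsilon^{-2}\sqrt n)$. Golan, Kociumaka, Kopelowitz, Porat and Uznański [GKKPU20] improved this to $\tilde O(\min\{\epsilon^{-2}\sqrt k,\ \epsilon^{-1.5}\sqrt n\})$ for distances up to $k$. To our knowledge, this is the state of the art.

**Homomorphic fingerprints.** Andoni, Goldberger, McGregor and Porat [AGMP13] designed linear sketches that can be rotated without access to the string. They recover distances up to $k$ exactly, with size $\tilde O(k)$ plus a term depending on the number of divisors of $n$. The extra term was removed in [GKKPU20]. A linear dependence on $k$ is unavoidable for exact answers.

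In the related problem of streaming pattern matching, Uznański [Uzn26] recently went below the square-root bound. There, the text is processed with a summary of the pattern at hand. Such one-way communication makes the shift distance easy, since the receiver can try all rotations of its own string. The difficulty in our problem is that neither encoder learns anything about the other input.

### 1.1 Our results

Our main result removes the polynomial dependence on both $n$ and $k$.

**Theorem 1 (Sketching Shift Distances).** *Let $|\Sigma|\le n^{O(1)}$ and $\epsilon\in(0,1)$. There is a sketch of $O(\epsilon^{-2}\log^3 n)$ bits with the following guarantee. For any $x,y\in\Sigma^n$, with probability at least $1-1/n$, the decoder outputs numbers $\eta_s$ such that*
$$(1-\epsilon)\,\mathrm{Ham}(x,\sigma^s y)\le\eta_s\le(1+\epsilon)\,\mathrm{Ham}(x,\sigma^s y)\qquad\text{for all } s\in\mathbb Z_n.$$
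*Encoding takes time $\tilde O(\epsilon^{-4}n)$, or $\tilde O(\epsilon^{-2}n)$ for binary strings. Decoding takes time $\tilde O(n+\epsilon^{-2})$.*

*For a threshold $k$ fixed in advance, $O(\epsilon^{-2}\log^2 n)$ bits suffice to distinguish distance at most $k$ from distance at least $(1+\epsilon)k$ at all rotations.*

Minimizing $\eta_s$ gives both the shift distance and a near-optimal alignment. The next theorem shows that logarithmic factors are needed, and so answers the question about constant size in the negative.

**Theorem 2 (Lower Bounds).** *Fix $c\ge20$. For infinitely many $n$, the following hold for binary strings and success probability $2/3$.*

*(a) Distinguishing $\mathrm{sh}(x,y)\le n/c$ from $\mathrm{sh}(x,y)>n/10$ requires $\Omega(\log n/(c\log c))$ bits, even for interactive public-coin protocols.*

*(b) Suppose the decoder must output a set that contains every $s$ with $\mathrm{Ham}(x,\sigma^s y)\le n/c$ and no $s$ with $\mathrm{Ham}(x,\sigma^s y)>n/10$. Then the sketch has $\Omega(\log^2 n/\log c)$ bits.*

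For constant $c$, part (b) matches the last statement of Theorem 1. We derive Theorem 1 from a sketch for general symmetries.

**Theorem 3 (Sketching Under a Group Action).** *Let $G$ be a group of order at most $n$ that acts on $\mathbb R^N$ by orthogonal maps. Let $d$ be the largest dimension of an irreducible complex representation of $G$. Let $\mathcal X\subset\mathbb R^N$ be a $G$-invariant set whose nonzero squared distances lie in $[1,n^{O(1)}]$.*

*For $\epsilon\in[1/n,1)$, there is a sketch of $O(\sqrt d\,\epsilon^{-2}\log^3 n)$ bits with the following guarantee. For any $x,y\in\mathcal X$, with probability at least $1-n^{-2}$, the decoder obtains a $(1\pm\epsilon)$-approximation of $\|x-gy\|_2^2$ for all $g\in G$.*

We add some comments on these statements.

- The factor $\epsilon^{-2}$ in Theorem 1 is necessary for $\epsilon\ge1/\sqrt n$, already for the single rotation $s=0$ [Woo04].
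- Abelian groups have $d=1$. This covers translations of images on a torus and XOR-shifts of Boolean functions. Every group has $d\le\sqrt{|G|}$, so the size is always $\tilde O(\epsilon^{-2}n^{1/4})$.
- For $p\in(0,2]$, the function $|a-b|^p$ is a squared Hilbert distance on $\mathbb R$ [Sch38]. Embedding symbol by symbol, the size bound of Theorem 1 also holds for $\|x-\sigma^s y\|_p^p$ on vectors with polynomially bounded integer entries.
- Suppose $G$ acts by isometries on a metric space with polynomial aspect ratio, and $\phi$ embeds that space into squared Euclidean distance with distortion $D\le n^{O(1)}$. The map $x\mapsto|G|^{-1/2}(\phi(u^{-1}x))_{u\in G}$ has no larger distortion, and $G$ acts on its image by permuting coordinates. Theorem 3 then gives a $(1+O(\epsilon))D$-approximation of the distance modulo $G$.
- We leave three questions open. The decision problem in Theorem 2(a) lies between $\log n$ and $\log^2 n$ bits. We do not know whether the factor $\sqrt d$ is needed. Finally, our sketch is not linear, and we give no turnstile algorithm.

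### 1.2 Technical Overview

We start from the method that Charikar and Waingarten [CW22] use to sketch clustering costs. Their cost is a sum over coordinates, and each term depends on a center that is unknown when the sketch is built. They sample coordinates in proportion to a proxy that does not involve the center. With each sample they recover *meta-data*: a small sketch from which the term can be evaluated later, for any center.

The shift distance has this form in the Fourier basis. With $\omega=e^{2\pi i/n}$ and the unitary Fourier transform,
$$\|x-\sigma^s y\|_2^2=\sum_{\xi\in\mathbb Z_n}\big|\hat x(\xi)-\omega^{s\xi}\hat y(\xi)\big|^2 .$$
Frequencies play the role of coordinates, and the rotation plays the role of the center. The energy $|\hat x(\xi)|^2$ is a proxy that rotations do not change. Each encoder can therefore sample frequencies by energy, using shared randomness, and attach the coefficients as meta-data.

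The obstacle is the quality of this proxy. In [CW22], centering makes every term comparable to its proxy. Here the distance can be far smaller than the total energy, and sampling gives only additive error $\epsilon\|x\|_2\|y\|_2$.

We resolve this by changing the vectors before sampling. For a guess $k$ of the distance, convolve $x$ with a Gaussian filter of variance $1/k$, and apply $t\mapsto e^{it}/\sqrt n$ to every entry. The resulting vector $F_x$ has three properties:

- It is a unit vector, however large $x$ is.
- Rotating $x$ rotates $F_x$.
- The expectation of $\langle F_x,F_{\sigma^s y}\rangle$ is $\exp(-\|x-\sigma^s y\|_2^2/2k)$.

When $k$ is the right scale, additive error $\epsilon$ in this inner product is relative error $O(\epsilon)$ in the distance. So it suffices to sample the frequencies of $F_x$, and to try $O(\log n)$ scales.

For a general group, frequencies become irreducible blocks of dimension at most $d$. The meta-data of a block is then a linear sketch with $O(\sqrt d)$ entries.

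**Remark (Comparison to earlier techniques).** Sampling with meta-data was introduced in [CJLW22] and cast as importance sampling in [CW22]. Our encoders hold their whole inputs, so they do not need the Count-Min step of [CW22]. They must instead agree on their samples. For this we use the threshold-sampling estimator for inner products of [DFMSZ24], and we claim no novelty for the additive estimate it gives in the Fourier basis.

The entries of $F_x$ are the random features of Rahimi and Recht [RR07]. Random features have been averaged over groups to obtain invariant kernels [MVP15], but averaging discards the individual alignments. Our contribution is to keep the features of the whole orbit and sample their spectrum. The proof of Theorem 2(a) adapts the code-quotient argument of [KN06, AIK08] to rotations.

## 2 Sketching Distances Under a Group Action

Throughout, $G$, $n$ and $d$ are as in Theorem 3, and $n$ exceeds a suitable constant. Norms are Euclidean, and inner products are linear in the first argument.

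### 2.1 Statement of Main Lemma

**Lemma 4 (Main Lemma).** *Let $k>0$ and $\alpha\in[n^{-2},1)$. There is a sketch of $O(\sqrt d\,\alpha^{-2}\log^2 n)$ bits with the following guarantee. For any $x,y\in\mathbb R^N$, with probability at least $1-n^{-3}$, the decoder outputs numbers $\tilde\kappa_g$ such that*
$$\Big|\tilde\kappa_g-\exp\Big(-\frac{\|x-gy\|^2}{2k}\Big)\Big|\le\alpha\qquad\text{for all } g\in G.$$

**Proof of Theorem 3 assuming Lemma 4.** Apply the lemma with $\alpha=\epsilon/100$ for $k=1,2,4,\dots,K$, where $K\le n^{O(1)}$ bounds all squared distances in $\mathcal X$. The total size is as claimed. All $O(\log n)$ applications succeed with probability at least $1-n^{-2}$, and we assume that they do.

Fix $g$, and write $D=\|x-gy\|^2$ and $\kappa(k)=e^{-D/2k}$. Let $\tilde\kappa(k)$ be the estimate of $\kappa(k)$. If $D=0$ then $\kappa(1)=1$. Otherwise $D\ge1$ and $\kappa(1)\le e^{-1/2}<0.61$. So the decoder correctly outputs $0$ exactly when $\tilde\kappa(1)>0.8$.

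In the remaining case, it finds the smallest $k$ with $\tilde\kappa(k)\ge1/2$ and outputs $-2k\ln\tilde\kappa(k)$. Such a $k$ exists because $\kappa(K)\ge e^{-1/2}>0.6$.

For this $k$ we have $\kappa(k)\ge0.49$. We also have $\kappa(k)<0.72$. This was shown above for $k=1$, and for $k>1$ it follows from $\kappa(k)^2=\kappa(k/2)<0.51$. Hence
$$|\ln\tilde\kappa(k)-\ln\kappa(k)|\le\frac{\epsilon}{49}\qquad\text{and}\qquad|\ln\kappa(k)|\ge0.32 .$$
Since $D=-2k\ln\kappa(k)$, the relative error is at most $\epsilon$. ∎

Subsection 2.2 constructs the meta-data for one block, and Subsection 2.3 shows how to sample blocks. Subsection 2.4 applies this to $F_x$ and proves the lemma.

### 2.2 Sketch for a Single Block

We need to estimate $\langle a,Ub\rangle$ when the encoders hold $a$ and $b$, and only the decoder knows $U$. We use sign projections, as in [AMS99].

**Lemma 5.** *Let $a,b\in\mathbb C^{d'}$ with $d'\le d$, and let $m=\lceil\sqrt d\rceil$. Draw $r_1,\dots,r_m,r'_1,\dots,r'_m$ independently and uniformly from $\{\pm1\}^{d'}$, and set*
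$$\tilde a=\frac1m\sum_{i=1}^m(r_i^{\mathsf T}a)\,r_i,\qquad\tilde b=\frac1m\sum_{i=1}^m(r_i'^{\mathsf T}b)\,r'_i .$$
*For every unitary matrix $U$,*
$$\mathbb E\langle\tilde a,U\tilde b\rangle=\langle a,Ub\rangle\qquad\text{and}\qquad\mathbb E|\langle\tilde a,U\tilde b\rangle|^2\le10\,\|a\|^2\|b\|^2 .$$

**Proof.** A uniform sign vector $r$ satisfies
$$\mathbb E[(r^{\mathsf T}a)r]=a,\qquad\mathbb E\|(r^{\mathsf T}a)r\|^2=d'\|a\|^2,\qquad\mathbb E|r^{\mathsf T}a|^4\le3\|a\|^4 .$$
The first identity and the independence of $\tilde a$ and $\tilde b$ give the expectation.

By Cauchy–Schwarz, $\mathbb E|\langle(r^{\mathsf T}a)r,v\rangle|^2\le3\|a\|^2\|v\|^2$ for any fixed $v$. Averaging $m$ independent copies gives
$$\mathbb E|\langle\tilde a,v\rangle|^2\le|\langle a,v\rangle|^2+\frac3m\|a\|^2\|v\|^2,\qquad\mathbb E\|\tilde b\|^2\le\Big(1+\frac dm\Big)\|b\|^2 .$$
Condition on $\tilde b$ and apply the first bound with $v=U\tilde b$. Then apply the same bound to $\tilde b$ with $v=U^*a$. This yields
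$$\mathbb E|\langle\tilde a,U\tilde b\rangle|^2\le\Big(1+\frac3m+\frac3m\Big(1+\frac dm\Big)\Big)\|a\|^2\|b\|^2\le10\,\|a\|^2\|b\|^2 .\qquad∎$$

When $d'=1$, we simply have $\tilde a=a$ and $\tilde b=b$.

### 2.3 Sampling Blocks with Meta-Data

The group acts unitarily on $\mathbb C^G$ by $(L_gF)(u)=F(g^{-1}u)$. Fix a decomposition of $\mathbb C^G$ into orthogonal irreducible invariant subspaces $V_\beta$, and an orthonormal basis of each. We call these subspaces *blocks*. There are at most $n$ blocks, each of dimension at most $d$.

Let $U_\beta(g)$ be the unitary matrix of $L_g$ on $V_\beta$. For $F,F'\in\mathbb C^G$, let $a_\beta$ and $b_\beta$ be the coordinates of their projections onto $V_\beta$. Then
$$\langle F,L_gF'\rangle=\sum_\beta\langle a_\beta,U_\beta(g)\,b_\beta\rangle .\tag{1}$$

For each block, the public randomness contains a threshold $t_\beta$, uniform in $(0,1]$, and the $2m$ sign vectors of Lemma 5. All of these are independent.

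- **Encoding.** Given $F$, compute $p_\beta=\|a_\beta\|^2$. For every block with $t_\beta\le p_\beta$, store a *record* containing $\beta$, $p_\beta$, and the products of $a_\beta$ with all $2m$ sign vectors.
- **Decoding.** Given the records of $F$ and $F'$, write $p'_\beta=\|b_\beta\|^2$ and output
$$Z_g=\sum_{\beta\text{ stored by both}}\frac{\langle\tilde a_\beta,U_\beta(g)\,\tilde b_\beta\rangle}{\min\{p_\beta,p'_\beta\}} .$$

**Lemma 6.** *Suppose $\|F\|,\|F'\|\le1$. For every $g\in G$,*
$$\mathbb EZ_g=\langle F,L_gF'\rangle\qquad\text{and}\qquad\mathbb E|Z_g-\mathbb EZ_g|^2\le20 .$$
*The number of records of each encoder is a sum of independent Bernoulli variables, with total mean at most $1$.*

**Proof.** The last statement follows from $\sum_\beta p_\beta=\|F\|^2$.

The thresholds are shared, so both encoders store $\beta$ with probability exactly $\min\{p_\beta,p'_\beta\}$. If this minimum is zero, the block contributes nothing to $Z_g$ or to (1). Otherwise, by Lemma 5, its contribution to $Z_g$ has mean $\langle a_\beta,U_\beta(g)b_\beta\rangle$ and second moment at most
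$$\frac{10\,p_\beta p'_\beta}{\min\{p_\beta,p'_\beta\}}=10\max\{p_\beta,p'_\beta\}\le10\,(p_\beta+p'_\beta).$$
The contributions of different blocks are independent. Summing over $\beta$ proves both bounds. ∎

### 2.4 Proof of Lemma 4

Draw a public Gaussian vector $\gamma\sim\mathcal N(0,I_N/k)$, and define the unit vector $F_x\in\mathbb C^G$ by
$$F_x(u)=|G|^{-1/2}\exp\big(i\langle\gamma,u^{-1}x\rangle\big).$$
Since $(g^{-1}u)^{-1}=u^{-1}g$,
$$\langle F_x,L_gF_y\rangle=\frac1{|G|}\sum_{u\in G}\exp\big(i\langle\gamma,u^{-1}(x-gy)\rangle\big).$$
The action is orthogonal, so each $\langle\gamma,u^{-1}(x-gy)\rangle$ is a centered Gaussian with variance $\|x-gy\|^2/k$. Therefore
$$\mathbb E_\gamma\langle F_x,L_gF_y\rangle=\kappa_g,\qquad\text{where }\kappa_g=\exp\Big(-\frac{\|x-gy\|^2}{2k}\Big).\tag{2}$$

One *repetition* draws $\gamma$ and applies Subsection 2.3 to $F_x$ and $F_y$. By Lemma 6 and (2), it gives $Z_g$ with $\mathbb EZ_g=\kappa_g$. Since $|\langle F_x,L_gF_y\rangle|\le1$ for every $\gamma$, we also have $\mathbb E|Z_g|^2\le21$.

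A *batch* averages $\mathrm{Re}\,Z_g$ over $\lceil400/\alpha^2\rceil$ independent repetitions. By Chebyshev's inequality, the average is within $\alpha/2$ of $\kappa_g$ with probability at least $0.79$. Let $\tilde\kappa_g$ be the median of $\Theta(\log n)$ independent batches. By a Chernoff bound and a union bound over $G$, all the medians are within $\alpha/2$, except with probability $n^{-4}$.

There are $R=\Theta(\alpha^{-2}\log n)$ repetitions in total. By Lemma 6 and a Chernoff bound, an encoder produces more than $2R$ records with probability at most $e^{-R/3}\le n^{-4}$. In that case it sends a failure symbol.

A record, together with the index of its repetition, consists of $O(\sqrt d)$ numbers. The next subsection shows that $O(\log n)$ bits per number suffice, at the price of a further error $\alpha/2$ and a further failure probability $n^{-4}$. The size is therefore $O(R\sqrt d\log n)$, and the total failure probability is at most $4n^{-4}\le n^{-3}$. ∎

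### 2.5 Storing the Records

There are at most $Rn\le n^6$ thresholds. Except with probability $n^{-4}$, all of them exceed $n^{-10}$. In that case every stored $p_\beta$ lies in $[n^{-10},1]$. Every stored product has modulus at most $\sqrt d$.

On this range, $Z_g$ is a sum of at most $n$ terms, and each term is an $n^{O(1)}$-Lipschitz function of the stored numbers. Round those numbers to multiples of $n^{-C}$ for a large constant $C$. This changes every $Z_g$ by at most $\alpha/2$, and hence changes every average and median by at most $\alpha/2$.

The encoder also need not compute the coordinates $a_\beta$ exactly. Lemma 6 applies to whichever vectors of norm at most $1$ it does compute. An error of $n^{-C}$ in these vectors changes the expectation (2) by $O(n^{-C})$, which the slack in the Chebyshev bound absorbs.

## 3 Sketching Shift Distances Between Strings

**Proof of Theorem 1.** If $\epsilon<2/n$, the encoder stores the whole string, which meets all the stated bounds. Assume that $\epsilon\ge2/n$.

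Choose a public random map $\phi:\Sigma\to\{0,1\}^\ell$ with $\ell=\Theta(\epsilon^{-2}\log n)$. By Hoeffding's inequality, with probability at least $1-n^{-2}$, all pairs of distinct symbols are mapped to distance $(1\pm\epsilon/10)\ell/2$. Applying $\phi$ to each symbol gives $\phi(x)\in\{0,1\}^{n\times\ell}$. The group $\mathbb Z_n$ acts by rotating the rows, and
$$\|\phi(x)-\sigma^s\phi(y)\|^2=(1\pm\epsilon/10)\,\frac\ell2\,\mathrm{Ham}(x,\sigma^s y)\qquad\text{for all } s.$$
Apply Theorem 3 with $G=\mathbb Z_n$, $d=1$ and accuracy $\epsilon/2$. Dividing its outputs by $\ell/2$ gives the numbers $\eta_s$. For binary strings, we skip $\phi$ and the division.

For a fixed threshold $k$, apply Lemma 4 once, with scale $k\ell/2$ and $\alpha=\epsilon/20$. Distance at most $k$ gives $\kappa_s\ge e^{-(1+0.1\epsilon)/2}$. Distance at least $(1+\epsilon)k$ gives $\kappa_s\le e^{-(1+0.8\epsilon)/2}$. These bounds differ by at least $0.14\epsilon>2\alpha$, so the decoder can separate the two cases.

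It remains to bound the time. The blocks of $\mathbb Z_n$ are spanned by its characters, so the $a_\beta$ are the Fourier coefficients of $F_{\phi(x)}$. In one repetition, the function $u\mapsto\langle\gamma,\sigma^{-u}\phi(x)\rangle$ is a sum of $\ell$ cyclic correlations. The encoder computes it by the fast Fourier transform, exponentiates each entry, and performs one more transform.

All quantities are polynomially bounded with high probability, so $O(\log n)$-bit arithmetic gives the accuracy required in Subsection 2.5. A repetition therefore takes time $\tilde O(\ell n)$, or $\tilde O(n)$ for binary strings. There are $\tilde O(\epsilon^{-2})$ repetitions over all scales.

For decoding, the average of $Z_s$ over a batch is a trigonometric polynomial in $s$, whose coefficients are read from the matched records. One transform evaluates it at all $s$. There are $O(\log^2 n)$ batches over all scales, so decoding takes time $\tilde O(n+\epsilon^{-2})$. ∎

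## Appendix A: Proof of Theorem 2

Both parts use strings made of interleaved square waves. Let $q$ be a large prime, let $1\le L<q$, and set $n=qL$. Identify $\mathbb Z_n$ with $\mathbb Z_q\times\mathbb Z_L$, so that rotations become translations by pairs $(s,r)$.

In this appendix $\omega=e^{2\pi i/q}$, and Fourier coefficients are normalized as averages. For $u\in\mathbb Z_q$, let $|u|$ be its cyclic distance from $0$.

Let $w(u)=1$ for $u\in\{0,\dots,(q-1)/2\}$, and $w(u)=-1$ otherwise. For $\xi\in(\mathbb Z_q^*)^L$ and $a\in\mathbb Z_q^L$, define
$$x_{\xi,a}(t,j)=w(\xi_jt+a_j).$$
The functions $w$ and $w(\cdot+u)$ differ at exactly $2|u|$ points. Hence
$$\mathrm{Ham}\big(x_{\xi,a},\sigma^{(s,0)}x_{\xi,b}\big)=2\sum_j|b_j-a_j+s\xi_j|.\tag{3}$$

### A.1 Deciding whether a good rotation exists

Set
$$L=\lceil4\ln q\rceil,\qquad\delta=\frac1{100c},\qquad\theta=\frac1\delta\ln\frac{10}\delta .$$
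Let $e\in\mathbb Z_q^L$ have independent coordinates. Each is uniform in $\mathbb Z_q$ with probability $\delta$, and otherwise uniform in $I=\{u:|u|\le\delta q\}$. For $h\in\mathbb Z_q^L$, write $\mu(h)=\mathbb E\,\omega^{h\cdot e}$.

**Claim 7.** *For large $q$, some $\xi\in(\mathbb Z_q^*)^L$ has both of the following properties.*

*(i) For all $a,b,s$ and all $r\ne0$, we have $\mathrm{Ham}(x_{\xi,a},\sigma^{(s,r)}x_{\xi,b})\ge n/4$.*

*(ii) Every nonzero $h$ with $h\cdot\xi=0$ satisfies $|\mu(h)|\le q^{-1/(2\theta)}$.*

**Proof.** We show that a uniformly random $\xi$ has each property with probability $1-o(1)$.

For (i), consider two waves with frequencies $\xi_j$ and $\xi_{j'}$, where $j\ne j'$. Whatever their phases, their normalized correlation has modulus at most
$$\sum_{v\in\mathbb Z_q}|\hat w(v)|\,\big|\hat w(-v\xi_j/\xi_{j'})\big| .$$
We have $\hat w(0)=1/q$, and $|\hat w(v)|\le1/|v|$ for $v\ne0$. The ratio $\xi_j/\xi_{j'}$ is uniform in $\mathbb Z_q^*$, so the sum has expectation $O(\log^2q/q)$. By Markov's inequality and a union bound, it is at most $1/2$ for all pairs $j\ne j'$ with probability $1-o(1)$. Then any two different waves disagree in at least $q/4$ positions, which gives (i).

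For (ii), let $\nu(v)$ be the average of $\omega^{vu}$ over $u\in I$. Parseval's identity gives $\sum_v|\nu(v)|^2=q/|I|\le1/\delta$. For $v\ne0$, we have $\mathbb E\,\omega^{ve_j}=(1-\delta)\nu(v)$. Since $\theta\ge2$,
$$\sum_{v\ne0}|\mathbb E\,\omega^{ve_j}|^\theta\le\frac{e^{-\delta\theta}}{\delta}=\frac1{10},\qquad\text{and so}\qquad\sum_h|\mu(h)|^\theta\le1.1^L=O(q^{0.4}).$$
Each nonzero $h$ satisfies $h\cdot\xi=0$ with probability at most $1/(q-1)$. Thus the sum of $|\mu(h)|^\theta$ over nonzero $h$ with $h\cdot\xi=0$ has expectation $O(q^{-0.6})$. It is at most $q^{-1/2}$ with probability $1-o(1)$, which gives (ii). ∎

**Proof of Theorem 2(a).** Fix $\xi$ as in Claim 7. The players receive $x_{\xi,a}$ and $x_{\xi,b}$, drawn from one of two distributions.

- *Close.* Choose $a$ and $s$ uniformly, and set $b=a-s\xi+e$. By (3), the expected distance at rotation $(s,0)$ is at most $3\delta n$. So the shift distance is at most $n/c$ with probability at least $0.97$.
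- *Far.* Choose $a$ and $b$ independently and uniformly. For fixed $s$, the values $2|b_j-a_j+s\xi_j|/q$ are independent, lie in $[0,1]$, and have mean at least $0.49$. By Hoeffding's inequality, their average is at most $1/10$ with probability at most $e^{-0.3L}\le q^{-1.2}$. A union bound over $s$, together with property (i), shows that the shift distance exceeds $n/10$ with probability $1-o(1)$.

Take a correct protocol that uses $B$ bits. We can fix its coins so that its acceptance probabilities under the two distributions differ by at least $0.3$.

Consider a rectangle $\mathcal A\times\mathcal B$ of pairs $(a,b)$. Fourier expansion gives
$$\Pr_{\rm close}[\mathcal A\times\mathcal B]=\sum_{h\,:\,h\cdot\xi=0}\overline{\widehat{1_{\mathcal A}}(h)}\;\widehat{1_{\mathcal B}}(h)\,\mu(h).$$
The term $h=0$ equals $\Pr_{\rm far}[\mathcal A\times\mathcal B]$. By property (ii), Cauchy–Schwarz and Parseval, the other terms sum to at most $q^{-1/(2\theta)}\Pr_{\rm far}[\mathcal A\times\mathcal B]^{1/2}$ in modulus.

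The protocol partitions the pairs into at most $2^B$ rectangles. Summing over them and applying Cauchy–Schwarz again gives $0.3\le q^{-1/(2\theta)}2^{B/2}$. Therefore
$$B\ge\frac{\log_2q}{\theta}-4=\Omega\Big(\frac{\log n}{c\log c}\Big).\qquad∎$$

### A.2 Listing the good rotations

**Proof of Theorem 2(b).** Set $M=\lceil2c\rceil$ and $L=\lfloor\ln q/(2\ln M)\rfloor$. Give both encoders the string $x_{\xi,0}$. For an output set $S$, let $S_0=\{s\in\mathbb Z_q:(s,0)\in S\}$. We show that a single output is correct for only a small fraction of the vectors $\xi$.

Suppose $S$ is correct for $\xi$. Divide $\mathbb Z_q$ into $M$ arcs of diameter at most $q/M$, and classify each $s$ by the arcs that contain the values $s\xi_j$. Some class has at least $q/M^L\ge\sqrt q$ elements. Subtracting one of them from all of them gives at least $\sqrt q$ values of $s$ with $|s\xi_j|\le q/(2c)$ for every $j$. By (3), all these values belong to $S_0$, so $|S_0|\ge\sqrt q$.

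Call $v\in\mathbb Z_q$ *aligned* if the average of $|sv|/q$ over $s\in S_0$ is at most $1/10$. This notion depends only on $S$. By (3) and correctness, the average of $|s\xi_j|/q$ over all $j$ and all $s\in S_0$ is at most $1/20$. So at least half of the coordinates of $\xi$ are aligned.

Since $\cos z\ge1-|z|$, every aligned $v$ satisfies
$$\Big|\frac1{|S_0|}\sum_{s\in S_0}\omega^{sv}\Big|\ge1-\frac{2\pi}{10}>\frac13 .$$
By Parseval's identity, the squares of these averages sum, over all $v$, to $q/|S_0|\le\sqrt q$. Hence at most $9\sqrt q$ values are aligned. It follows that $S$ is correct for at most
$$2^L(9\sqrt q)^{L/2}q^{L/2}=(6q^{3/4})^L$$
vectors $\xi$.

Fix the coins so that the decoder is correct for at least two thirds of the $(q-1)^L$ vectors $\xi$. The two sketches are equal, so a sketch of $B$ bits allows at most $2^B$ outputs. Thus $2^B(6q^{3/4})^L\ge\frac23(q-1)^L$, which gives
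$$B=\Omega(L\log q)=\Omega\Big(\frac{\log^2n}{\log c}\Big).\qquad∎$$
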